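\documentclass[reqno,11pt]{amsart}
\usepackage[top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\def\p{\partial}
\def\d{\,\mathrm{d}}
\def\R{\mathbb{R}}
\def\eps{\varepsilon}
\def\dv{\operatorname{div}}
\def\l{\langle}
\def\r{\rangle}
\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\D{\mathcal{D}}
\def\I{\mathcal{I}}
\def\K{\mathcal{K}}
\def\L{\mathcal{L}}
\def\N{\mathcal{N}}
\def\P{\mathcal{P}}
\def\T{\mathcal{T}}
\def\X{\mathcal{X}}
\def\m{\mathsf{m}}
\def\sB{\mathsf{B}}
\def\sD{\mathsf{D}}
\def\sE{\mathsf{E}}
\def\sH{\mathsf{H}}
\def\sK{\mathsf{K}}
\def\sM{\mathsf{M}}
\def\sQ{\mathsf{Q}}
\def\sZ{\mathsf{Z}}
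\def\sq{\mathsf{q}}
\def\ff{\mathfrak{f}}
\def\fh{\mathfrak{h}}
\def\fr{\mathfrak{r}}
\def\fa{\mathfrak{a}}
\def\fG{\mathfrak{G}}
\def\bn{\bar\nabla}
\def\ls{\lesssim}

\begin{document}
\title[Euler limit and Prandtl layer for non-shear flows]{Incompressible Euler limit and Prandtl layer from the Boltzmann equation for non-shear flows in the half-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the incompressible Euler equations from the hard-sphere Boltzmann equation with Maxwell reflection in a half-space, for arbitrary analytic initial velocity and temperature. No shear structure and no smallness is assumed. If $\eps$ is the Mach number, the Knudsen number may be $\eps^q$ for any $q>1$, and the estimates are uniform in the accommodation coefficient $\alpha\in[0,1]$. Near the wall the solutions converge to the solution of the nonlinear three-dimensional Prandtl system, with a Dirichlet, Robin or Neumann condition according to the size of $\alpha$. The kinetic initial data are well prepared and are constructed in the proof. The main tool is a conormal analytic energy estimate in which the singular flux of the sound waves cancels. No Hilbert expansion and no Knudsen layer is needed.
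\end{abstract}
\maketitle

\section{Introduction}

\subsection{Boltzmann equation with Maxwell boundary condition}
Let $\Omega=\Omega_0\times\R_+$, where $\Omega_0$ is $\R^2$ or $\mathbb T^2$. We study
\begin{equation}\label{BE}
\eps\p_tF+v\cdot\nabla_xF=\frac1{\eps\delta^2}B(F,F),\qquad x\in\Omega,\ v\in\R^3 .
\end{equation}
The Mach and Strouhal numbers equal $\eps$, the Knudsen number is $\eps\delta^2$, and the Reynolds number is $\delta^{-2}$. Knudsen number $\eps^q$ corresponds to $\delta=\eps^{(q-1)/2}$. The operator $B$ is the symmetric bilinear hard-sphere operator,
\[
B(F,F)(v)=\int_{\R^3\times\mathbb S^2}|(v-v_1)\cdot\omega|\,\{F(v')F(v_1')-F(v)F(v_1)\}\d\omega\d v_1,
\]
where $v'=v-((v-v_1)\cdot\omega)\omega$ and $v_1'=v+v_1-v'$. Put $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$ and $\tilde v=(v_1,v_2,-v_3)$. The wall is at rest, has unit temperature, and has accommodation coefficient $\alpha\in[0,1]$:
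\begin{equation}\label{MBC}
F(v)=(1-\alpha)F(\tilde v)+\alpha\sqrt{2\pi}\,\mu(v)\int_{v_3'<0}|v_3'|F(v')\d v'\qquad(x_3=0,\ v_3>0).
\end{equation}
As $\eps,\delta\to0$, the fluctuation of $F$ around $\mu$ should be governed by the Euler system
\begin{equation}\label{Euler}
\p_tu^0+u^0\cdot\nabla u^0+\nabla\pi=0,\quad \p_t\theta^0+u^0\cdot\nabla\theta^0=0,\quad\dv u^0=0,\quad u^0_3|_{x_3=0}=0,
\end{equation}
except in a Prandtl layer of thickness $\delta$.

\subsection{Historical remarks}
Without a wall, this limit was proved by De Masi, Esposito and Lebowitz \cite{DEL} for smooth solutions and by Saint-Raymond \cite{SR} for renormalized ones. Bardos, Golse and Paillard \cite{BGP} allowed a wall whose accommodation coefficient vanishes fast enough in the limit.

When $\alpha$ is of order one, the problem contains the inviscid limit with the no-slip condition. On the fluid side this limit was justified for analytic data by Sammartino and Caflisch \cite{SC}. See \cite{WWZ1} for an energy proof, \cite{NN} for a proof without expansions, and \cite{WWZ2} for compressible fluids. On the kinetic side, the known results restrict either the Reynolds number or the flow. Jang and Kim \cite{JK} (see also \cite{CJK}) treat analytic flows without shear structure, for hard spheres and $\alpha=1$, when $\eps$ is exponentially small in a power of $1/\delta$. Kim and Nguyen \cite{KN} take $\eps$ to be a large power of $\delta$, and consider $O(\delta)$ perturbations of shear flows. The closest work is that of Jiang, Wang, Wu and Zhang \cite{JWWZ}. They construct a Hilbert expansion with Prandtl and Knudsen layers for $q=2$, fixed $\alpha\in(0,1]$ and all cutoff kernels, and justify it when the leading profiles are shear flows. They discuss other values of $q$ formally and leave non-shear flows open.

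For a shear flow the Euler solution is stationary and the Prandtl system reduces to heat equations. We remove the shear assumption, for every $q>1$. To our knowledge this is the first derivation from \eqref{BE}--\eqref{MBC} of a Prandtl layer in which the nonlinear terms are active at leading order.

\subsection{Notations}
A bar denotes the first two components of a vector. We set
\[
\eta=\eps\delta,\quad N=\lceil\delta^{-2}\rceil,\quad\ell=2\eps\log\frac1{\eps\delta^2},\quad\p_0=\eps\p_t,\quad Y=(\p_0,\p_1,\p_2),\quad\D=\p_0+v\cdot\nabla_x .
\]
Let $\Gamma(a,b)=\mu^{-1/2}B(\sqrt\mu a,\sqrt\mu b)$ and $\L=-2\Gamma(\sqrt\mu,\cdot)=\nu-\K$, where $\nu\sim1+|v|$. For $F=\mu+\eps\sqrt\mu\,g$, the problem becomes
\begin{gather}
\T g:=\eps^{-1}\D g+\eta^{-2}\L g=\eps\eta^{-2}\Gamma(g,g),\label{geq}\\
g(v)=(1-\alpha)g(\tilde v)+\alpha P_\gamma g\quad(x_3=0,\ v_3>0),\qquad P_\gamma g=\sqrt{2\pi\mu}\int_{v_3'<0}|v_3'|\sqrt{\mu}\,g\d v'.\label{gbc}
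\end{gather}
The scalar product of $L^2_v$ is $\l\cdot,\cdot\r$. The norms of $L^2(\mathrm dv)$ and $L^2(\nu^{\pm1}\mathrm dv)$ are $|\cdot|_2$ and $|\cdot|_\pm$, and $\|\cdot\|$ is the $L^2$ norm in all variables except $t$. The kernel $\N$ of $\L$ consists of the functions
\[
U=\big(\rho+u\cdot v+\theta\tfrac{|v|^2-3}2\big)\sqrt\mu .
\]
We identify $U$ with $(\rho,u,\theta)$ and write $p=\rho+\theta$. The orthogonal projection on $\N$ is $\P$. We also put $\I(u,\theta)=(u\cdot v+\theta\frac{|v|^2-5}2)\sqrt\mu$, with $u_3=0$ if $u$ has only two components. The Burnett functions and transport coefficients are
\[
\A_{ij}=(v_iv_j-\tfrac13|v|^2\delta_{ij})\sqrt\mu,\quad\B_i=\tfrac{|v|^2-5}2v_i\sqrt\mu,\quad\kappa_1=\l\L^{-1}\A_{13},\A_{13}\r,\quad\kappa_2=\tfrac25\l\L^{-1}\B_3,\B_3\r .
\]

We use the following classical facts \cite{CIP,GPS}. The operator $\L$ is self-adjoint, $\P\Gamma=0$, and
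\begin{equation}\label{facts}
\l\L a,a\r\ge c_0|\P^\perp a|_+^2,\qquad|\L a|_-\le C|\P^\perp a|_+,\qquad|\Gamma^+(a,b)|_-\le C|a|_+|b|_+ .
\end{equation}
Here $\Gamma^+$ and $\K^+$ are obtained from $\Gamma$ and $\K$ by giving both the gain and the loss terms a plus sign. The operator $\K^+$ is compact on $L^2_v$.

Let $\varphi=x_3/(1+x_3)$, and let $\iota\in(0,1]$ be a small absolute constant, to be fixed in Section \ref{S4}. For $\m\in\mathbb N_0^4$ and a radius $\sigma\in(0,1]$, define
\begin{gather*}
D^\m=(\iota\varphi)^{\m_3}\p_0^{\m_0}\p_1^{\m_1}\p_2^{\m_2}\p_3^{\m_3},\qquad\omega_{n,r}=\frac{\sigma^n(n+1)^r}{n!},\\
[a]_{(n)}^2=\sum_{|\m|=n}\|D^\m a\|^2_{L^2(\Omega_0)},\qquad[a]_{r,J}^2=\sum_{n\le J}\omega_{n,r}^2[a]_{(n)}^2 .
\end{gather*}
These brackets are functions of $(t,x_3,v)$. Their norms in $L^2(\mathrm dx_3\mathrm dv)$ are $\|a\|_{(n)}$ and $\|a\|_{r,J}$, and a superscript $\pm$ indicates the measure $\nu^{\pm1}\mathrm dx_3\mathrm dv$. The subscripts $*$ and $\flat$ abbreviate $(3,N-3)$ and $(4,N-2)$. Constants never depend on $\eps,\delta,\alpha$. A constant is \emph{absolute} if it is also independent of the data, of $\sigma$ and of $\iota$.

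\subsection{Main result}
Let $(u^{in},\theta^{in})$ satisfy $\dv u^{in}=0$ and $u^{in}_3|_{x_3=0}=0$. Let $V^{b,in}(\bar x,z)$ be an $\R^3$-valued layer profile with $V^{b,in}|_{z=0}=-(\bar u^{in},\theta^{in})|_{x_3=0}$. Assume that, for some $C_0$ and all $n,j\ge0$,
\begin{equation}\label{data}
\begin{gathered}
\|\nabla^n(u^{in},\theta^{in})\|_{L^2(\Omega)}\le C_0^{n+1}n!,\\
(1+z)^j\|\bn^n\p_z^jV^{b,in}(\cdot,z)\|_{L^2(\Omega_0)}\le C_0^{n+j+1}n!\,j!\,e^{-z/C_0}.
\end{gathered}
\end{equation}
For any analytic Euler datum one may take $V^{b,in}=-e^{-z}(\bar u^{in},\theta^{in})|_{x_3=0}$. Let $(u^0,\theta^0,\pi)$ be the local smooth solution of \eqref{Euler} with datum $(u^{in},\theta^{in})$ \cite{Tem}.

\begin{theorem}\label{T1}
There are $T,\ell_0,C>0$, depending only on $C_0$, with the following property. For all $\eps\in(0,1)$, $\delta\in(0,\frac14]$ and $\alpha\in[0,1]$ such that $\ell\le\ell_0$, the problem \eqref{BE}--\eqref{MBC} has a solution $F=\mu+\eps\sqrt\mu\,g\ge0$ on $[0,T]$ satisfying
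\begin{gather}
\big\|g(0)-\I(u^{in},\theta^{in})-\I(V^{b,in})(\bar x,x_3/\delta)\big\|\le C(\delta+\ell),\label{T1a}\\
\sup_{0\le t\le T}\|g(t)-\I(u^0,\theta^0)(t)\|\le C(\sqrt\delta+\ell),\qquad\int_0^T\big|\sup_x|g|\big|_+^2\d t\le C.\label{T1b}
\end{gather}
\end{theorem}

For Knudsen number $\eps^q$ with any $q>1$, the error is thus $O(\eps^{(q-1)/4}+\eps\log\frac1\eps)$.

To describe the layer, consider the Prandtl system for $V^P=(\bar u^P,\theta^P)(t,\bar x,z)$:
\begin{equation}\label{Pr}
\begin{cases}
(\p_t+\bar u^P\cdot\bn+w^P\p_z-\kappa_1\p_z^2)\bar u^P=-\bn\pi|_{x_3=0},\qquad w^P=-\int_0^z\bn\cdot\bar u^P\d z',\\
(\p_t+\bar u^P\cdot\bn+w^P\p_z-\kappa_2\p_z^2)\theta^P=0,\\
\kappa_1\p_z\bar u^P=\frac{\fa}{\sqrt{2\pi}}\bar u^P,\quad\kappa_2\p_z\theta^P=\frac{4\fa}{5\sqrt{2\pi}}\theta^P\quad\text{at }z=0,\\
V^b|_{t=0}=V^{b,in},\qquad\text{where }V^b:=V^P-(\bar u^0,\theta^0)|_{x_3=0}.
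\end{cases}
\end{equation}
Here $\fa\in[0,\infty]$, and for $\fa=\infty$ the third line means $V^P|_{z=0}=0$. We consider weak solutions such that, for some $C$ and all $n$,
\begin{equation}\label{class}
\begin{gathered}
\|\bn^nV^b\|_{L^\infty_tL^2}\le C^{n+1}n!,\qquad z\p_zV^P\in L^\infty_tL^2,\qquad\p_zV^P\in L^2_tL^2,\\
V^P,\ \bn V^P,\ z\p_zV^P\in L^2_tL^\infty .
\end{gathered}
\end{equation}

\begin{theorem}\label{T2}
Take a sequence of parameters with $\delta\to0$, $\ell\to0$ and $\alpha/(\eps\delta)\to\fa\in[0,\infty]$. Then \eqref{Pr} has exactly one solution on $[0,T]$ in the class \eqref{class}. The solutions constructed in Theorem \ref{T1} satisfy
\[
g(t,\bar x,\delta z,v)\longrightarrow\I(V^P)\quad\text{strongly in }L^2_{loc}\big([0,T]\times\Omega_0\times[0,\infty);L^2_v\big).
\]
\end{theorem}

\begin{remark}
Every fixed $\alpha>0$ gives the no-slip Prandtl system. If $V^b\not\equiv0$, Theorem \ref{T2} shows that the error in \eqref{T1b} is at least $c\sqrt\delta$. The rate is then optimal whenever $\ell\ls\sqrt\delta$, in particular for $1<q<5$. The Robin coefficients are those found in the Stokes--Fourier limit by Masmoudi and Saint-Raymond \cite{MS}.
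\end{remark}

\begin{remark}
The result has two limitations. First, the fluid data are arbitrary, but $F(0)$ is constructed, subject to \eqref{T1a}. We do not treat exact local Maxwellian data, or a freely prescribed initial remainder as in \cite{JWWZ}. Second, as in \cite{JK,KN}, the gas consists of hard spheres, since we need $|v|\ls\nu$. For shear flows, \cite{JWWZ} therefore covers cases that we do not, and it also gives higher-order terms.
\end{remark}

\subsection{Sketch of ideas and novelties}
The remainder has size $\sqrt\delta$ in $L^2$. This is the size of the layer itself, so the estimates must close at a critical scale. As in \cite{KN,JWWZ}, the term involving the normal gradient of the layer is converted into a loss of one tangential derivative by Hardy's inequality and the conservation of mass. Non-shear flows raise four further difficulties.

\emph{The collision operator.} Linearization at a non-shear Maxwellian does not commute with tangential derivatives. We keep the operator $\L$ and subtract the local Maxwellian of the solution itself, in the spirit of \cite{LYY}. The Maxwellian is parametrized by five \emph{normal fluxes}, because the equation controls the normal derivatives of these quantities.

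\emph{Conormal derivatives.} The normal velocity is now of order one, which requires conormal analyticity, as in \cite{WWZ1}. But $\varphi\p_3$ does not commute with $\eps^{-1}v_3\p_3$; compare \cite{MRS}. We use an energy with the signature of the wave operator, $|\nabla f|^2-\frac35|\p_0f|^2$. Its $O(1/\eps)$ acoustic flux is an exact time derivative (Lemma \ref{Llin}).

\emph{Truncation.} We use only $N\approx\delta^{-2}$ derivatives. At order $N$ a crude estimate without loss of derivatives suffices, since its growth rate $\delta^{-2}$ is absorbed by the decrease of the radius. This decrease depends on the solution, as in Chemin's method \cite{Che}.

\emph{The data.} Analyticity in $\eps\p_t$, used also in \cite{KN,JKL}, imposes many compatibility conditions. We meet them by starting from equilibrium at time $-2\ell$ and applying a force that vanishes for $t\ge0$. The force multiplies $F$, so it preserves positivity.

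\subsection{Organization of this paper}
Section \ref{S2} constructs the approximate solution. Section \ref{S3} solves the remainder equation for fixed parameters. Section \ref{S4} contains the uniform estimates and the proof of Theorem \ref{T1}. Theorem \ref{T2} is proved in Section \ref{S5}. Throughout, $\ell_0$ is taken as small as needed. Note that $\eps\le\ell$, $N\ge16$ and $1\le N\delta^2\le2$.

\section{The approximate solution}\label{S2}

\subsection{Calculus in analytic spaces}
The radius always lies in $[\sigma_0/2,\sigma_0]$, where $\sigma_0\le1$ is chosen below.

\begin{lemma}\label{Lcalc}
Let $3\le r\le7$ and $N-3\le J\le N+1$, and write $[\cdot]=[\cdot]_{r,J}$. Then $\|a\|_{L^\infty(\Omega_0)}\ls[a]_*$, and
\begin{gather}
[ab]\ls[a]_*[b]+[a][b]_*,\qquad[\Gamma(a,b)]\ls\Gamma^+([a]_*,[b])+\Gamma^+([a],[b]_*),\label{tame}\\
[Ya]+\varphi[\p_3a]\ls[a]_{r+1,J+1},\qquad\sup_{x_3}\,[a]^2\ls\|[a]\|_{L^2_{x_3}}\|[\p_3a]\|_{L^2_{x_3}}.\label{der}
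\end{gather}
If $a|_{x_3=0}=0$ and $k\in\{2,\infty\}$, then
\begin{equation}\label{hardy}
\|\varphi^{-1}[a]\|_{L^k_{x_3}}\ls\|[a]\|_{L^k_{x_3}}+\|[\p_3a]\|_{L^k_{x_3}} .
\end{equation}
\end{lemma}

\begin{proof}
For $|\m|=n$, Leibniz' formula reads $D^\m(ab)=\sum_k\binom nk\sum_{|\m'|=k}c_{\m\m'}D^{\m'}a\,D^{\m-\m'}b$, with $c_{\m\m'}\ge0$ and $\sum_{|\m'|=k}c_{\m\m'}=1$. Estimate the factor of lower order by $H^2(\Omega_0)\subset L^\infty$, apply Cauchy--Schwarz in $\m'$, and sum over $\m$. This gives
\[
[ab]_{(n)}\ls\sum_{k\le n/2}\binom nk\big([a]_{(k)}+[a]_{(k+2)}\big)[b]_{(n-k)}+(a\leftrightarrow b).
\]
For $k\le n/2$ we have $\binom nk\omega_{n,r}\le2^r\frac{\sigma^k}{k!}\omega_{n-k,r}$. Also $\sum_{k\le J/2}\frac{\sigma^k}{k!}([a]_{(k)}+[a]_{(k+2)})\ls[a]_*$. Young's inequality gives the product estimate, and Minkowski's inequality gives the one for $\Gamma$.

The first bound in \eqref{der} follows from the definitions. The second follows from
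\begin{equation}\label{comm}
\p_3D^\m a=D^\m\p_3a+\m_3\iota\varphi'D^{\m-e_3}\p_3a,\qquad n\,\omega_{n,r}\le2^r\omega_{n-1,r}.
\end{equation}
Finally, treating $\m_3=0$ and $\m_3\ge1$ separately, we have $[a]\le\int_0^{x_3}[\p_3a]\d y+C\varphi[\p_3a]$ when $a|_{x_3=0}=0$. Since $\varphi^{-1}=1+x_3^{-1}$, Hardy's inequality gives \eqref{hardy}.
\end{proof}

\subsection{Local Maxwellians and normal fluxes}
Let $\Pi a=(\rho,u,\theta)\in\N$ be defined by
\begin{equation}\label{Pi}
u_3=\l v_3\sqrt\mu,a\r,\quad p=\l v_3^2\sqrt\mu,a\r,\quad\bar u=\l v_3^2\bar v\sqrt\mu,a\r,\quad\theta=\tfrac25\l v_3\B_3,a\r .
\end{equation}
A direct computation shows that $\Pi$ is the identity on $\N$. Hence
\begin{equation}\label{Pib}
|a-\Pi a|_+\le C|\P^\perp a|_+,\qquad|\Pi a|\le C|v_3a|_- .
\end{equation}
We say that $\Phi$ has \emph{order $j$} if $\Phi(U)=\sum_{k\ge j}\eps^{k-j}\Phi_k(U)$, where $\Phi_k$ is a homogeneous polynomial of degree $k$, independent of $\eps$, with coefficients bounded by $C^k$. If $\Phi$ depends on $v$, we require the bound $C^ke^{-|v|^2/8}$.

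\begin{lemma}\label{LM}
For $\eps|U|$ small there is a unique Maxwellian $\mu+\eps\sqrt\mu\,\sM(U)$ near $\mu$ with $\Pi\sM(U)=U$. It has the following properties.

{\rm(i)} $\sM(U)=U+\eps\sQ(U)$, where $\sQ$ has order $2$, $\Pi\sQ=0$, and $\sQ_2(U)-U^2/(2\sqrt\mu)\in\N$. Moreover $\L\sM=\eps\Gamma(\sM,\sM)$.

{\rm(ii)} $\sQ(U)$ is even in $v_3$ if $u_3=0$, and vanishes if $(u,\theta)=0$. Moreover $\P(v_3\sQ(U))=u_3\,\sq(U)$, where $\sq$ has order $1$.

{\rm(iii)} Let $\Phi$ have order $j\in\{1,2\}$. Suppose that $[U]_{r,J}\ls1$ and $[W]_*\le\beta$, where $\beta\ge1$ and $\eps\beta$ is small. Then
\[
[\Phi(U)]_{r,J}\ls1,\qquad[\Phi(U+W)-\Phi(U)]_{r,J}\ls\beta^{j-1}[W]_{r,J},
\]
with an extra factor $e^{-|v|^2/8}$ if $\Phi$ depends on $v$.
\end{lemma}

\begin{proof}
The Maxwellians near $\mu$ are $M=\mu\exp(X/\sqrt\mu)$ with $X\in\N$ small. The map $X\mapsto\Pi((M-\mu)/\sqrt\mu)$ is holomorphic and tangent to the identity. The inverse function theorem, Cauchy's estimates and $B(M,M)=0$ give (i).

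If $u_3=0$, the Maxwellian has no normal mass flux, so it is even in $v_3$. If $(u,\theta)=0$, it equals $(1+\eps\rho)\mu$. When $u_3=0$, the moments of $v_3\sQ$ against the even elements of $\N$ vanish by parity. The moment against $v_3\sqrt\mu$ vanishes because $\Pi\sQ=0$. So $\P(v_3\sQ)$ is divisible by $u_3$, which proves (ii).

By \eqref{tame}, a monomial of degree $k$ in $(U,W)$ that contains a factor $W$ is bounded by $C^k\beta^{k-1}[W]_{r,J}$. Summing over $k$ gives (iii).
\end{proof}

\subsection{Interior part}
Let $\mathscr A=\P v\cdot\nabla$ be the acoustic operator on $L^2(\Omega;\N)$. With the boundary condition $u_3=0$ it is skew-adjoint, and it annihilates $U^{in}=\I(u^{in},\theta^{in})$. Put
\[
\chi_0(t)=\big(1+e^{-(t+2\ell)/\eps}\big)^{-1},\qquad\varpi(t)=\min\big(1,e^{(t+2\ell)/\eps}\big).
\]
Cauchy's estimates give $|\p_0^j\chi_0|\le Cj!\,\varpi$ and $|\p_0^j\chi_0'|\le Cj!\,\eps^{-1}e^{-|t+2\ell|/\eps}$. Below, $\p^\m=\p_0^{\m_0}\cdots\p_3^{\m_3}$.

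\begin{proposition}\label{PE}
There is $T_0>0$ such that the forced compressible Euler system
\begin{equation}\label{CE}
\eps^{-1}\P\D\sM(U^E)=\chi_0'U^{in},\qquad u_3^E|_{x_3=0}=0,
\end{equation}
has a solution $U^E=\chi_0U^{in}+X$ on $(-\infty,T_0]$ with
\begin{equation}\label{CEb}
\|\p^\m U^E\|+\|\p^\m\p_tX\|\le C^{|\m|+1}|\m|!\,\varpi\qquad\text{for all }\m .
\end{equation}
Moreover $\|U^E-\I(u^0,\theta^0)\|\le C\ell$ on $[0,T_0]$.
\end{proposition}

\begin{proof}
\emph{The linear problem.} Let $X=\mathscr GH:=\int_{-\infty}^te^{-(t-s)\mathscr A/\eps}H(s)\d s$. The derivatives $Y$ commute with $\mathscr G$. Normal derivatives of $X=(\rho,u,\theta)$ are recovered from
\begin{gather*}
\p_3p=\eps H_{u_3}-\p_0u_3,\qquad\p_3u_3=\tfrac35(\eps H_p-\p_0p)-\bn\cdot\bar u,\\
\p_t(\p_3\bar u-\bn u_3)=\p_3H_{\bar u}-\bn H_{u_3},\qquad\p_t(\tfrac35p-\rho)=\tfrac35H_p-H_\rho .
\end{gather*}
Thus $a_n(X)=\max_{|\m|=n}c_1^{\m_3}\|\p^\m X\|$ satisfies
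\[
a_n(X)\le C\int_{-\infty}^ta_n(H)\d s+Cc_1a_n(X)+C\eps a_{n-1}(H).
\]
Fix $c_1$ small and set $A_n=\max(a_n,a_{n+1},a_{n+2})$. Then
\begin{equation}\label{Alin}
A_n(\mathscr G\P\D\Phi)\le C\int_{-\infty}^tA_{n+1}(\Phi)\d s+C\eps A_n(\Phi).
\end{equation}
The embeddings $H^2\subset L^\infty$ and $H^1\subset L^4$ give $A_n(XX')\le C\sum_k\binom nkA_k(X)A_{n-k}(X')$.

\emph{Existence.} Let $\varrho(t)=\varrho_0-\lambda_0\int_{-\infty}^t\varpi$, and assume $\lambda_0(T_0+3\ell)\le\varrho_0/2$. Put
\[
\mathfrak n_k(X)=\sum_n\sup_{t\le T_0}\frac{\varrho(t)^nA_n(X(t))}{n!\,\varpi(t)^k}.
\]
For $\varrho_0$ small, $\mathfrak n_1(\chi_0U^{in})\le C$. We have $\mathfrak n_2(XX')\le C\mathfrak n_1(X)\mathfrak n_1(X')$ and
\[
(n+1)\int_{-\infty}^t\varrho(t)^n\varrho(s)^{-n-1}\varpi(s)\d s\le2/\lambda_0 .
\]
Since $\varpi$ is nondecreasing, \eqref{Alin} gives
\begin{equation}\label{CK}
\mathfrak n_1(\mathscr G\P\D\Phi)\le C(\lambda_0^{-1}+\eps)\,\mathfrak n_2(\Phi).
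\end{equation}
System \eqref{CE} is $X=-\mathscr G\P\D\sQ(\chi_0U^{in}+X)$. For $\lambda_0$ large and $\eps$ small, the right side is a contraction on $\{\mathfrak n_1(X)\le1\}$. This fixes $\lambda_0$, and then $T_0$.

\emph{The time derivative.} We have $\p_tX=-\mathscr G\P\D\big(\sQ'(U^E)(\chi_0'U^{in}+\p_tX)\big)$. Use the norms with $\varrho/2$ in place of $\varrho$. In these norms $\p_tX=\eps^{-1}\p_0X$ is finite, and the term containing it on the right is absorbed by \eqref{CK}, provided $\lambda_0$ was chosen large enough. By \eqref{Alin} and $\int\eps^{-1}e^{-|s|/\eps}\d s=2$, the other term satisfies $A_n\le C(n+1)!\,\varrho^{-n-1}\varpi$. This is summable with the radius $\varrho/2$, and \eqref{CEb} follows.

\emph{The incompressible limit.} Integrating \eqref{CEb} in time gives $\|U^E(0)-U^{in}\|\le C\ell$. Let $1+\eps\rho'$, $\eps u'$, $1+\eps p'$ be the density, velocity and pressure of the Maxwellian associated with $U^E$. Then $(\rho',u',p')=(\rho^E,u^E,p^E)+O(\eps)$ in $H^3$, and $u_3'=0$ on the wall. For $t\ge0$ the time derivatives of these fields are bounded and $\chi_0'\le\eps$. The mass equation therefore gives $\dv u'=O(\eps)$. With $d_t=\p_t+u'\cdot\nabla$, system \eqref{CE} yields, in $L^2$,
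\[
\tfrac35d_tp'+\eps^{-1}\dv u'=O(\eps),\qquad d_tu'+\eps^{-1}\nabla p'=O(\eps),\qquad d_t(\tfrac35p'-\rho')=O(\eps).
\]
Decrease $T_0$ so that $(u^0,\theta^0)\in C^1([0,T_0];H^4)$. After reflection across the wall, $\pi$ is a sum of double Riesz transforms of the $u^0_iu^0_j$, so $\pi,\p_t\pi,\nabla\pi\in L^\infty_tL^2$. In the $L^2$ energy estimate for $(p'-\eps\pi,\ u'-u^0,\ \frac35p'-\rho'-\theta^0)$, the terms in $\eps^{-1}$ cancel. Gronwall's lemma gives the last assertion.
\end{proof}

\subsection{Viscous boundary layer and the force}
We correct the wall values by an artificial layer, as in \cite{Kato}; it need not solve the Prandtl system. Define
\begin{gather*}
(\bar u^c,\theta^c)(t,\bar x,z)=V^{b,in}-e^{-z}(\bar u^E-\bar u^{in},\theta^E-\theta^{in})|_{x_3=0},\qquad\Psi=\delta e^{-x_3}\int_0^{x_3/\delta}\bar u^c\d z,\\
U^b=\I\big((\p_3\Psi,-\bn\cdot\Psi),\ \theta^c|_{z=x_3/\delta}\big).
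\end{gather*}
Then $\mathscr AU^b=0$, and the velocity and temperature of $U^E+U^b$ vanish on the wall.

Next, convolve a translated Heaviside function with a smooth probability density supported in an interval of length $\eps$, and with the normalized indicator functions of intervals of lengths $\eps/j$, $1\le j\le N+1$ (cf.\ \cite[Section 1.3]{Hor}). The total length is at most $\eps(2+\log(N+1))\le\ell$. We obtain a smooth $\chi$ with
\[
\chi=0\ \text{ for }t\le-2\ell,\qquad\chi=1\ \text{ for }t\ge-\ell,\qquad|\p_0^j\chi|\le2^jj!\ \text{ for }j\le N+1 .
\]
Put $\chi_1(t)=\chi(t-\ell)$, $U^a=\chi(U^E+U^b)$ and $\sM^a=\sM(U^a)$. On the wall, $\sM^a$ is a multiple of $\sqrt\mu$, so it satisfies \eqref{gbc} for every $\alpha$.

The force is $\psi=\mathbf 1_{|v|\le1}\,c/\sqrt\mu$, where $c(t,x)\in\N$ is determined by
\begin{equation}\label{psi}
\P\big(\psi(\sqrt\mu+\eps\sM^a)\big)=(1-\chi_1)\,\eps^{-1}\P\D\sM^a .
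\end{equation}
The map $c\mapsto\P(\mathbf 1_{|v|\le1}c)$ is positive definite on $\N$, so \eqref{psi} is solved by a Neumann series in $\eps\sM^a$. Note that $\psi=0$ unless $-2\ell\le t\le0$. The residual is
\[
R=\psi(\sqrt\mu+\eps\sM^a)-\eps^{-1}\D\sM^a,\qquad\P R=-\chi_1\eps^{-1}\P\D\sM^a .
\]

\begin{lemma}\label{Lapp}
There is $\sigma_0\in(0,1]$, depending only on $C_0$, such that for $t\le T_0$,
\begin{gather}
[U^a]_{7,N+1}+\delta[\p_3U^a]_{6,N}+[\p_3u^a_3]_{6,N}+[\eps\psi]_{6,N}+\eps[\P R]_{6,N}+\eta e^{|v|^2/10}[R]_{6,N}\ls1,\label{app1}\\
\|\P R\|_{6,N}+\eta\|R\|^-_{6,N}\ls\sqrt\delta .\label{app2}
\end{gather}
\end{lemma}

\begin{proof}
We have $\varphi^j|\p_3^j(a(x_3/\delta))|\le z^j|\p_z^ja|$ at $z=x_3/\delta$. For $\sigma_0$ small, \eqref{data}, \eqref{CEb} and the trace inequality therefore give the first three bounds in \eqref{app1}. They also give
\[
\|U^E\|_{7,N+1}+\|\p_3U^E\|_{6,N}\ls1,\qquad\|U^b\|_{7,N+1}+\delta\|\p_3U^b\|_{6,N}+\|\p_3u_3^b\|_{6,N}\ls\sqrt\delta .
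\]
By Lemma \ref{LM}, $\D\sM^a$ is $O(\delta^{-1})$ in $L^\infty_{x_3}$ and $O(\delta^{-1/2})$ in $L^2_{x_3}$, with Gaussian decay in $v$. Its projection is
\[
\P\D\sM^a=\p_0U^a+\chi\mathscr AU^E+\eps\P(\p_0+\bar v\cdot\bn)\sQ(U^a)+\eps\p_3\big(u_3^a\sq(U^a)\big).
\]
This is $O(1)$ in both spaces, by \eqref{der} and \eqref{hardy}. Hence so is $\eps\psi$. This proves every bound except the one for $\|\P R\|_{6,N}$.

On the support of $\chi_1$ we have $\chi=1$, so
\[
\eps^{-1}\P\D\sM^a=\chi_0'U^{in}+\p_tU^b+\P\D\big(\sQ(U^a)-\sQ(U^E)\big).
\]
There $\eps^{-1}e^{-(t+2\ell)/\eps}\le\eps\delta^4$. So the first term is $O(\delta)$, and the second is $O(\sqrt\delta)$ by \eqref{CEb}. The tangential part of the third is $O(\|U^b\|_{7,N+1})$. Its normal part is $\p_3\{u_3^b\sq(U^E)+u_3^a(\sq(U^a)-\sq(U^E))\}$, which is $O(\sqrt\delta)$ by \eqref{der} and \eqref{hardy}.
\end{proof}

\subsection{The remainder equation}
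We solve \eqref{BE}--\eqref{MBC} with $\eps^2\psi F$ added to the right side of \eqref{BE}, and with $F=\mu$ for $t\le-2\ell$. For $t\ge0$ this is the original problem. Write $g=\sM^a+\hat f$. Then $\hat f$ vanishes for $t\le-2\ell$, satisfies \eqref{gbc}, and solves
\begin{equation}\label{hat}
\T\hat f=\hat h:=\eps\eta^{-2}\Gamma(2\sM^a+\hat f,\hat f)+\eps\psi\hat f+R .
\end{equation}
We also need a second form of this equation. Set
\[
W=\Pi\hat f,\qquad U=U^a+W,\qquad\sZ=\sQ(U)-\sQ(U^a),\qquad f=\hat f-\eps\sZ,\qquad G=f-W .
\]
Then $\Pi f=W$ and $g=\sM(U)+G$. Since $\L\sM=\eps\Gamma(\sM,\sM)$,
\begin{equation}\label{feq}
\T f=h:=\eps\eta^{-2}\Gamma(2\sM(U)+G,G)-\D\sZ+\eps\psi\hat f+R .
\end{equation}
The normal velocity of $W$ vanishes on the wall by \eqref{gbc}, so $\sZ$ is even in $v_3$ there. Hence
\begin{equation}\label{fbc}
f(v)=(1-\alpha)f(\tilde v)+\alpha P_\gamma f+\alpha\fr\quad(x_3=0,\ v_3>0),\qquad\int_{v_3>0}v_3\sqrt\mu\,\fr\d v=0,
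\end{equation}
with $\fr=-\eps(I-P_\gamma)\sZ$. We shall often write the equation $\T f=h$ as
\begin{equation}\label{normal}
v_3\p_3f=\eps h-(\p_0+\bar v\cdot\bn)f-(\eps\delta^2)^{-1}\L f .
\end{equation}

\section{Solutions to the remainder equation}\label{S3}

Fix $T'\le T_0$ and $\Lambda\ge-1/\eps$. Let $\mathcal H$ be a translation-invariant norm for (vector-valued) functions on $\Omega_0$, and put
\[
a^\sharp(v)=\sup_{t\le T',\,x_3}e^{-\Lambda t}\|a(t,\cdot,x_3,v)\|_{\mathcal H}.
\]

\begin{lemma}\label{Ltr}
Suppose that $a$ vanishes for $t\le-2\ell$, satisfies \eqref{gbc}, and solves $\eps\delta^2\D a+\nu a=S$. Then $|a^\sharp|_+\le C|(\nu+\eta^2\Lambda)^{-1}S^\sharp|_+$, with $C$ absolute.
\end{lemma}

\begin{proof}
The function $e^{-\Lambda t}a$ is damped at the rate $\nu+\eta^2\Lambda\ge\nu/2$. For $v_3<0$ the backward characteristic misses the wall, so $a^\sharp\le(\nu+\eta^2\Lambda)^{-1}S^\sharp$. For $v_3>0$ one must add at most $a^\sharp(\tilde v)+P_\gamma a^\sharp$. This involves only velocities with $v_3<0$.
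\end{proof}

Take $\Lambda=0$ and $\mathcal H=H^2(\Omega_0)$. Let $\X(T')$ be the space of functions vanishing for $t\le-2\ell$, with the norm $|a^\sharp|_++\|\sqrt\nu\,a\|_{L^2_{t,x_3,v}H^2_{\bar x}}$. We call $a$ \emph{regular} if $D^\m a\in\X(T')$ for every $\m$.

\begin{lemma}\label{Lloc}
There is an absolute $c_*>0$ with the following property. Let $\hat f$ be a regular solution of \eqref{hat}, \eqref{gbc} on $(-\infty,T']$ with $\eps|\hat f^\sharp|_+\le c_*$. Then $F\ge0$, and $\hat f$ extends as a regular solution up to time $\min(T'+\tau,T_0)$. Here $\tau>0$ depends on $\eps,\delta$ but not on $T'$.
\end{lemma}

\begin{proof}
Write \eqref{hat} as $\eps\delta^2\D\hat f+\nu\hat f=\K\hat f+\eta^2\hat h$. The operator on the left is inverted along characteristics. Its inverse obeys Lemma \ref{Ltr} and the energy inequality
\[
\|e^{-\Lambda t}(\nu+\eta^2\Lambda)^{1/2}a\|_{L^2_{t,x,v}}\le\|e^{-\Lambda t}(\nu+\eta^2\Lambda)^{-1/2}S\|_{L^2_{t,x,v}}.
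\]
In both norms $\K$ contributes a factor $C(\eta^2\Lambda)^{-1/2}$, which is small if $\eta^2\Lambda$ is a large absolute constant. By \eqref{facts}, $\eps\Gamma(b,\cdot)$ contributes $C\eps|b^\sharp|_+$, where $b^\sharp$ is taken without time weight.

There are two consequences. First, the linear problem $\T a=\eps\eta^{-2}\Gamma(b,a)+\eps\psi a+S$ with \eqref{gbc} is uniquely and boundedly solvable in $\X$ if $\nu^{-1}S\in\X$ and $\eps|b^\sharp|_+$ is small. Second, let $\tau=1/\Lambda$. The iteration for \eqref{hat} is a contraction on the set of functions that agree with $\hat f$ up to $T'$ and satisfy $\eps|a^\sharp|_+\le Cc_*$ up to $T'+\tau$. Indeed, by \eqref{app1}, the past and the source contribute $O(c_*+\eps)$ to $\eps|a^\sharp|_+$.

Difference quotients in $(t,\bar x)$ solve linear problems of the above type, so all $Y$-derivatives belong to $\X$. For conormal derivatives let $X_s$ be the flow of $\varphi\p_3$. Then $a\circ X_s$ satisfies \eqref{gbc} if $a$ does, and
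\[
\T(a\circ X_s)=(\T a)\circ X_s+\eps^{-1}(X_s'-1)(v_3\p_3a)\circ X_s .
\]
By \eqref{normal}, $\nu^{-1}v_3\p_3a\in\X$ as soon as $a$, $Ya$ and $\nu^{-1}\T a$ belong to $\X$. Hence the difference quotients along $X_s$ are bounded in $\X$. Induction on the number of conormal derivatives, and then on the number of $Y$-derivatives, proves regularity.

Finally, $\phi=F/\sqrt\mu=\sqrt\mu+\eps g$ solves a transport equation whose source is the gain term. Its damping coefficient is $\nu(1+O(c_*+\eps))-\eta^2\eps\psi\ge\nu/2$. The negative part $\phi_-\le\eps|g|$ is a subsolution of this equation and of \eqref{gbc}, with source at most $C\K^+\phi_-+C\eps\Gamma^+(|g|,\phi_-)$. The proof of Lemma \ref{Ltr}, with $\mathcal H=L^\infty$ and $\Lambda$ large, gives $|\phi_-^\sharp|_+\le\frac12|\phi_-^\sharp|_+$. So $F\ge0$.
\end{proof}

For a regular solution, \eqref{normal} shows that $\nu^{-1}v_3\p_3\hat f$ is regular. Hence $\p_3W$ is regular, and so are $f$ and $\nu^{-1}v_3\p_3f$ when $\eps W$ is small. Also, $D^\m\hat f$ and $D^\m f$ vanish on the wall if $\m_3\ge1$. This justifies the integrations by parts below.

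\section{Uniform estimates for the remainder equation}\label{S4}

\subsection{$L^2$ estimates in analytic spaces}
We begin with a linear estimate. For a solution of $\T f=h$ and \eqref{fbc}, put $d_n=\eta^{-1}\|\P^\perp f\|^+_{(n)}$ and
\[
b_n^2=\frac\alpha\eps\int_{v_3<0}|v_3|\,[(I-P_\gamma)f]_{(n)}^2\big|_{x_3=0}\d v,\qquad e_n^2=\frac\alpha\eps\int_{v_3>0}v_3[\fr]_{(n)}^2\d v .
\]
Quantities of order $-1$ are zero.

\begin{lemma}\label{Llin}
Let $f$ and $\nu^{-1}h$ be regular, and let $\iota$ be small. For $0\le n\le N$ there is a quadratic functional $\mathcal E_n[f]$ such that
\begin{equation}\label{equiv}
\big|\mathcal E_n-\|f\|_{(n)}^2\big|\le C\iota\big(\|f\|_{(n)}^2+n^2\|f\|_{(n-1)}^2\big)
\end{equation}
and
\begin{equation}\label{lin}
\begin{aligned}
\frac{\mathrm d}{\mathrm dt}\mathcal E_n+c_0d_n^2+b_n^2\le{}&e_n^2+C\iota n^2d_{n-1}^2+C(n+1)\|f\|_{(n)}^2+C\big(\eta\|h\|^-_{(n)}+n\eta\|h\|^-_{(n-1)}\big)^2\\
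&+\frac C{n+1}\|\P h\|_{(n)}^2+Cn\|\P h\|_{(n-1)}^2 .
\end{aligned}
\end{equation}
The constant $C$ is absolute.
\end{lemma}

\begin{proof}
\emph{Tangential derivatives.} If $\m_3=0$, then $D^\m$ commutes with the equation and with \eqref{fbc}. Let $f^\perp=(I-P_\gamma)f$ on $\{v_3<0\}$. In $L^2(|v_3|\mathrm dv)$, the squared norm of the outgoing trace minus that of the incoming trace is
\[
|f^\perp|^2-|(1-\alpha)f^\perp(\tilde v)+\alpha\fr|^2\ge\alpha\big(|f^\perp|^2-|\fr|^2\big),
\]
by convexity. In the energy identity for $D^\m f$ this produces $b_n^2-e_n^2$.

\emph{Conormal derivatives.} Let $|\m|=n$ and $m=\m_3\ge1$. Put
\[
\ff=\p^{\m-e_3}f,\qquad\fh=\p^{\m-e_3}h,\qquad w=(\iota\varphi)^{2m},\qquad\Pi\ff=(\rho,u,\theta),\qquad\fG=\ff-\Pi\ff .
\]
Each $\p_i\ff$, $0\le i\le3$, solves $\T\p_i\ff=\p_i\fh$. Add the energy identities with weight $w$, using the coefficients $\epsilon_0=-\frac35$ and $\epsilon_1=\epsilon_2=\epsilon_3=1$:
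\begin{equation}\label{wid}
\sum_i\epsilon_i\Big\{\frac{\mathrm d}{\mathrm dt}\int w|\p_i\ff|_2^2\d x+\frac2{\eta^2}\int w\l\L\p_i\ff,\p_i\ff\r\d x-2\int w\l\p_i\fh,\p_i\ff\r\d x\Big\}=\mathcal J,
\end{equation}
where $\mathcal J=\eps^{-1}\int w'\sum_i\epsilon_i\l v_3\p_i\ff,\p_i\ff\r\d x$. To estimate this flux, set $\p=(\p_0,\dots,\p_3)$ and
\[
\Xi=(\eps\delta^2)^{-1}|\P^\perp\ff|_++|Y\ff|_++\eps|\fh|_- .
\]
By \eqref{normal}, \eqref{Pib} and $|v|\ls\nu$, we have $|v_3\p_i\ff|_-+|\p_i\Pi\ff|\le C\Xi$ for every $i$. Therefore
\[
\l v_3\p_i\ff,\p_i\ff\r=2\p_ip\,\p_iu_3+\l v_3\p_i(\ff+\Pi\ff),\p_i\fG\r=2\p_ip\,\p_iu_3+O(\Xi|\p\fG|_+).
\]
The conservation laws $\P\D\ff=\eps\P\fh$ give
\[
\p_0u+\nabla p=A,\qquad\tfrac35\p_0p+\dv u=A',\qquad|A|+|A'|\le C(|\p\fG|_2+\eps|\P\fh|_2).
\]
The conservation of mass also gives $|\p u_3|\le C(|Y\ff|_2+\eps|\P\fh|_2)\le C\Xi$. Substituting for $\nabla p$ and $\p_0p$, we find the key identity
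\[
\sum_i\epsilon_i\p_ip\,\p_iu_3=\big(\bn\cdot\bar u\ \p_0u_3-\p_0\bar u\cdot\bn u_3\big)+A\cdot\nabla u_3-A'\p_0u_3 .
\]
After integration in $\bar x$, the bracket equals $\eps\p_t(u_3\bn\cdot\bar u)$. Hence
\begin{equation}\label{flux}
\Big|\mathcal J-2\frac{\mathrm d}{\mathrm dt}\int w'u_3\bn\cdot\bar u\d x\Big|\le C\int|w'|\Big(\frac1\eps\Xi|\p\fG|_++|\P\fh|_2\big(|Y\ff|_2+\eps|\P\fh|_2\big)\Big)\d x .
\end{equation}
Now use $|w'|\le2n\iota(\iota\varphi)^m(\iota\varphi)^{m-1}$, and give the weight $(\iota\varphi)^m$ to $\p\fG$. Summed over $\m$, the right side of \eqref{flux} is at most
\[
Cn\iota\,d_n\big(d_{n-1}+\delta\|f\|_{(n)}+\delta\eta d_n+\eta\|h\|^-_{(n-1)}\big)+Cn\|\P h\|_{(n-1)}\big(\|f\|_{(n)}+\|\P h\|_{(n-1)}\big).
\]
Since $n\delta^2\le2$, this is at most $C\iota d_n^2$ plus the right side of \eqref{lin}.

\emph{Conclusion.} Define
\[
\mathcal E_n=\sum_{|\m|=n,\ \m_3=0}\|D^\m f\|^2+\sum_{|\m|=n,\ \m_3\ge1}\int\Big(w\sum_i\epsilon_i|\p_i\ff|_2^2-2w'u_3\bn\cdot\bar u\Big)\d x .
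\]
The terms with $i=3$ are the $\|D^\m f\|^2$. For $i\le2$ we have $\sqrt w\,|\p_i\ff|\le\iota|D^{\m-e_3+e_i}f|$. The last term is at most $Cn\iota\|f\|_{(n-1)}\|f\|_{(n)}$. This proves \eqref{equiv}. For the same reason the total dissipation is at least $(2c_0-C\iota)d_n^2$. The source terms are at most $C\|\P h\|_{(n)}\|f\|_{(n)}+C\eta\|h\|^-_{(n)}d_n$. Young's inequality gives \eqref{lin}.
\end{proof}

We return to the regular solution of \eqref{hat}. For $j=0,1$ put
\[
\sB_j(t)=1+\Big|\sup_{s\le t,\,x_3}e^{-j(t-s)/\eps}[\hat f(s)]_\flat\Big|_+,\qquad\sB=\sB_1\le\sB_0,
\]
where the radius $\sigma(t)$ is used for all $s\le t$. The radius is defined by
\begin{equation}\label{ode}
\sigma'=-\lambda\sB^2,\qquad\sigma(-2\ell)=\sigma_0,
\end{equation}
with $\lambda$ to be chosen. This ordinary differential equation is well posed, since $\sB$ is locally Lipschitz in $(t,\sigma)$. Write $\omega_n=\omega_{n,5}$ and
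\begin{gather*}
\sE=\|\hat f\|_{5,N},\qquad\sH=\sB\|\hat f\|_{11/2,N},\qquad\mathsf e^2=\sum_{n<N}\omega_n^2e_n^2,\\
\sD^2=\sum_{n<N}\omega_n^2\big(d_n[f]^2+b_n[f]^2\big)+\omega_N^2d_N[\hat f]^2,\\
\sK=\eta^{-1}\|G\|^+_{5,N-1}+\delta\|\p_3W\|_{5,N-1}+\delta\|v_3\p_3G\|^-_{5,N-1}.
\end{gather*}
We work on a time interval on which
\begin{equation}\label{H}
\sigma\ge\frac{\sigma_0}2,\qquad\sE^2\le\delta,\qquad\int_{-2\ell}^t\sK^2\d s\le\delta,\qquad\sB_0\le\eps^{-3/4}.
\end{equation}
In particular $\eps\sB\le\eps^{1/4}$. Implicit constants are independent of $\lambda$. Lemma \ref{LM} gives
\begin{equation}\label{basic}
[W]_\flat+\big|[G]_\flat\big|_+\ls\sB,\qquad[\sZ]_{r,J}\ls\sB e^{-|v|^2/8}[W]_{r,J}.
\end{equation}
The second inequality in \eqref{der} gives
\begin{equation}\label{sup}
\sup_{x_3}\,[W]_{5,N-1}^2\ls\delta^{-1}\sE\sK,\qquad\int|v_3|\sup_{x_3}\,[G]_{5,N-1}^2\d v\ls\eps\sK^2 .
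\end{equation}
For a Hilbert-valued function $a$ with $a(-2\ell)=0$, we have
\begin{equation}\label{time}
\sup_{s\le t}e^{-2j(t-s)/\eps}|a(s)|^2\le\frac C\eps\int_{-2\ell}^te^{-2j(t-s)/\eps}\big(|a|^2+|\p_0a|^2\big)\d s .
\end{equation}
Since $[\p_0a]_\flat\ls[a]_{5,N-1}$ and $\sigma$ decreases, \eqref{time} and \eqref{H} imply
\begin{equation}\label{Kflat}
\sK_\flat:=\eta^{-1}\|G\|^+_\flat+\delta\|\p_3W\|_\flat\ls\sqrt{\delta/\eps}.
\end{equation}

\begin{lemma}\label{Lnl}
Under \eqref{H},
\begin{gather}
\sK\ls\sD+\sH+\sqrt\delta,\qquad\|\P h\|_{9/2,N-1}+\|\P\hat h\|_{5,N}\ls\sH+\sqrt\delta,\label{nl1}\\
\eta\|h\|^-_{5,N-1}+\eta\sum_{n=N-1}^N\omega_n\|\hat h\|^-_{(n)}+\mathsf e\ls\eps^{1/4}\sD+\sH+\sqrt\delta .\label{nl2}
\end{gather}
\end{lemma}

\begin{proof}
In this proof $(\rho,u,\theta)$ and $p$ are the components of $W$.

\emph{Step 1: the dissipation.} For $n\in\{N-1,N\}$ we have $\omega_n\le\delta\omega_{n,11/2}$. By \eqref{basic},
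\begin{equation}\label{top}
\eta^{-1}\omega_n\|\eps\sZ\|^+_{(n)}\ls\sH\qquad(n=N-1,N).
\end{equation}
Apply \eqref{Pib} to $G=(I-\Pi)f$ at orders below $N$, and to $G=(I-\Pi)\hat f-\eps\sZ$ at order $N$. This gives $\|G\|^+_{5,N}\ls\eta(\sD+\sH)$. Since $N\delta^2\le2$, it follows that
\begin{equation}\label{extra}
\begin{gathered}
\delta\|Yf\|^+_{5,N-1}\ls\|W\|_{11/2,N}+\delta N\|G\|^+_{5,N}\ls\sH+\eps\sD,\\
\|\hat f\|^+_{11/2,N}\ls\|\hat f\|_{11/2,N}+\eps(\sD+\sH).
\end{gathered}
\end{equation}
Now \eqref{normal} and \eqref{Pib} yield
\begin{equation}\label{Kb}
\sK\ls\sD+\sH+\eta\|h\|^-_{5,N-1}.
\end{equation}

\emph{Step 2: the full source $h$.} We have
\[
\p_3\sZ=\sQ'(U)\p_3W+(\sQ'(U)-\sQ'(U^a))\p_3U^a .
\]
The second term contributes $O(\eps\sE)$ to $\eta\|h\|^-_{5,N-1}$, by \eqref{app1}. Apply \eqref{tame} to the first term and to $\Gamma(2\sM(U)+G,G)$, after separating the value of the coefficient at $U^a$. When the high norm falls on $W$ in the coefficient, take it in $L^\infty_{x_3}$. By \eqref{basic}, \eqref{sup} and \eqref{Kflat}, these two terms contribute at most a constant times
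\[
\eps\sB\sK+\eps\sK_\flat\sup_{x_3}\,[W]_{5,N-1}\ls\eps^{1/4}\sK+(\eps\sE\sK)^{1/2}.
\]
Also $\eta\|Y\sZ\|^+_{5,N-1}\ls\eta\sB\|W\|_{6,N}\ls\eps\sH$. The terms $\eps\psi\hat f$ and $R$ are bounded by Lemma \ref{Lapp}. Thus
\[
\eta\|h\|^-_{5,N-1}\ls\eps^{1/4}\sK+\sH+\sqrt\delta .
\]
Together with \eqref{Kb}, this proves the bounds for $\sK$ and $h$.

\emph{Step 3: the top orders.} For $n\in\{N-1,N\}$, use \eqref{tame} with $r=11/2$, and then \eqref{extra}:
\[
\eta\,\omega_n\big\|\eps\eta^{-2}\Gamma(2\sM^a+\hat f,\hat f)\big\|^-_{(n)}\le\big\|\Gamma(2\sM^a+\hat f,\hat f)\big\|^-_{11/2,N}\ls\sB\|\hat f\|^+_{11/2,N}\ls\sH+\eps^{1/4}\sD .
\]
The rest of $\hat h$, and $\P\hat h=\P(\eps\psi\hat f+R)$, are bounded by Lemma \ref{Lapp}.

\emph{Step 4: the macroscopic source.} Take the moments of \eqref{hat} against $\sqrt\mu$ and $v_3\sqrt\mu$. By \eqref{Pi}, they express $\p_3u_3$ and $\p_3p$ through moments of $Y\hat f$ and $\eps\P\hat h$. Hence
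\begin{equation}\label{u3p}
\begin{gathered}
\|\p_3(u_3,p)\|_{9/2,N-1}\ls\|\hat f\|_{11/2,N}+\eps\sqrt\delta,\\
\|\p_3p\|\ls\sE+\eps\sqrt\delta,\qquad\sup_{x_3}\,[\p_3u_3]_*\ls\sB .
\end{gathered}
\end{equation}
The tangential part of $\P\D\sZ$ is $O(\sH)$ in $\|\cdot\|_{9/2,N-1}$, by \eqref{basic}. With $\mathsf z=\sq(U)-\sq(U^a)$, the normal part is
\[
\p_3\P(v_3\sZ)=\p_3\big\{u_3\,\sq(U^a)+u_3^a\,\mathsf z+u_3\,\mathsf z\big\}.
\]
In each product the first factor vanishes on the wall. For such a product $ab$, \eqref{tame} and \eqref{der} give
\[
[\p_3(ab)]_{9/2,N-1}\ls\big([\p_3a]_*+\varphi^{-1}[a]_*\big)[b]_{11/2,N}+\big([\p_3a]_{9/2,N-1}+\varphi^{-1}[a]_{9/2,N-1}\big)[b]_\flat .
\]
We have $[\mathsf z]_{11/2,N}\ls[W]_{11/2,N}$ and $[\mathsf z]_\flat\ls\sB$. In the first two products, take the factor built from $U^a$ in $L^\infty_{x_3}$. In the third, take the low norms in $L^\infty_{x_3}$. Then \eqref{hardy}, \eqref{app1} and \eqref{u3p} bound the normal part by $C(\sH+\eps\sB\sqrt\delta)$. This completes \eqref{nl1}.

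\emph{Step 5: the wall.} Write $\{a\}=[a]_{5,N-1}|_{x_3=0}$. By \eqref{basic}, and since $u_3=0$ on the wall,
\[
\mathsf e^2\ls\alpha\eps\sB^2\big(\{(\bar u,\theta)\}^2+\{p\}^2\big).
\]
The functionals in \eqref{Pi} that define $\bar u$ and $\theta$ vanish on $\sqrt\mu$. On the wall, $f-P_\gamma f$ equals $f^\perp$ for $v_3<0$ and $(1-\alpha)f^\perp(\tilde v)+\alpha\fr$ for $v_3>0$. Hence
\begin{equation}\label{slip}
\frac\alpha\eps\{(\bar u,\theta)\}^2\ls\sD^2+\mathsf e^2 .
\end{equation}
Also $\{p\}^2\le2\|p\|_{11/2,N-1}\|\p_3p\|_{9/2,N-1}$. With \eqref{u3p} we obtain $\mathsf e^2\ls\eps^{1/2}(\sD^2+\mathsf e^2)+\sH^2+\delta$. This finishes the proof.
\end{proof}

\begin{lemma}\label{L2}
If $\iota$ is a small absolute constant and $\lambda$ is large, then under \eqref{H},
\begin{equation}\label{L2est}
\sE(t)^2+\int_{-2\ell}^t\big(\sD^2+\sH^2+\sK^2+\mathsf e^2\big)\d s\le C\delta(t+2\ell).
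\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal E^{(r)}=\sum_{n<N}\omega_{n,r}^2\mathcal E_n[f]+\omega_{N,r}^2\mathcal E_N[\hat f]$. By \eqref{basic}, $\|f-\hat f\|_{r,N}\ls\eps^{1/4}\|\hat f\|_{r,N}$. Together with \eqref{equiv} and \eqref{comm}, this shows that $\mathcal E^{(r)}\sim\|\hat f\|^2_{r,N}$ for $r=5$ and $r=11/2$, if $\iota$ is small.

Differentiate $\sigma^2\mathcal E^{(5)}$. By \eqref{ode}, the weights contribute $-2\lambda\sigma\sB^2\mathcal E^{(11/2)}\le-c\lambda\sH^2$. Apply \eqref{lin} to $f$ for $n<N$, and to $\hat f$, with $\fr=0$, for $n=N$. By \eqref{top},
\[
\omega_{N-1}d_{N-1}[\hat f]\le\omega_{N-1}d_{N-1}[f]+C\sH .
\]
Since $n\omega_n\le32\omega_{n-1}$, the terms $C\iota n^2d_{n-1}^2$ are absorbed, up to $C\sH^2$, under an absolute smallness condition on $\iota$. Lemma \ref{Lnl} bounds all other terms. We arrive at
\[
\frac{\mathrm d}{\mathrm dt}\big(\sigma^2\mathcal E^{(5)}\big)+c\sD^2+c\lambda\sH^2\le C\big(\eps^{1/2}\sD^2+\sH^2+\delta\big).
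\]
Fix $\lambda$ large and integrate from $-2\ell$. Lemma \ref{Lnl} then controls $\sK$ and $\mathsf e$.
\end{proof}

\subsection{$L^\infty$ estimates in analytic spaces}
We pass from $L^2$ to $L^\infty$ along characteristics, as in \cite{Guo}. Tangential regularity makes one Duhamel iteration sufficient.

\begin{lemma}\label{Linf}
If $\iota$ is a small absolute constant, then under \eqref{H}, for $j=0,1$,
\begin{equation}\label{Best}
\sB_j(t)^2\le C+\frac C\eps\int_{-2\ell}^te^{-2j(t-s)/\eps}\big(\delta^{-1/2}\sK+\eps\sK^2\big)\d s .
\end{equation}
\end{lemma}

\begin{proof}
Fix $t$, freeze the radius at $\sigma(t)$, and write $a^\sharp=\sup_{s\le t,\,x_3}e^{-j(t-s)/\eps}[a]_\flat$. Every $D^\m\hat f$ satisfies \eqref{gbc}, trivially so if $\m_3\ge1$. By \eqref{comm} and \eqref{normal},
\begin{align*}
(\eps\delta^2\D+\nu)D^\m\hat f={}&D^\m(\K\hat f+\eta^2\hat h)\\
&+\m_3\iota\varphi'D^{\m-e_3}\big(\eta^2\hat h-\L\hat f-\eps\delta^2(\p_0+\bar v\cdot\bn)\hat f\big).
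\end{align*}
The last term in the bracket has the same order as $D^\m\hat f$, and $\m_3\eps\delta^2|\bar v|\le C\nu$. For the other two terms in the bracket, use $n\omega_{n,4}\le16\omega_{n-1,4}$. Apply Lemma \ref{Ltr}, with $\Lambda=-j/\eps$, to the vector $(\omega_{|\m|,4}D^\m\hat f)_{|\m|\le N-2}$. With an absolute $C$,
\[
|\hat f^\sharp|_+\le C\big(|\K^+\hat f^\sharp|_2+\iota|\hat f^\sharp|_++|\eta^2\hat h^\sharp|_-\big).
\]
By \eqref{facts}, \eqref{tame} and \eqref{app1}, $|\eta^2\hat h^\sharp|_-\ls\eps\sB_0|\hat f^\sharp|_++\eta$. Since $\K^+$ is compact, for each $\zeta>0$ we have
\[
|\K^+a|_2\le\zeta|a|_2+C_\zeta\big||v_3|^{1/2}a\big|_2 .
\]
Take $\iota$ and $\zeta$ small, and use $\hat f=W+\eps\sZ+G$. Then
\[
|\hat f^\sharp|_+\ls1+W^\sharp+\big||v_3|^{1/2}G^\sharp\big|_2 .
\]
Apply \eqref{time} to $W$ for fixed $x_3$, and to $G$ for fixed $(x_3,v)$. Then \eqref{sup} and $\sE\le\sqrt\delta$ give \eqref{Best}.
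\end{proof}

\subsection{Proof of Theorem \ref{T1}}
The constants $\sigma_0$, $\iota$ and $\lambda$ are now fixed. Let $T\le T_0$ and $T_1=T+2\ell$. The function $\hat f=0$ is a regular solution up to $t=-2\ell$. It extends by Lemma \ref{Lloc}, and \eqref{H} holds for a short time.

As long as \eqref{H} holds and $t\le T$, Lemma \ref{L2} gives $\sE^2+\int\sK^2\le C\delta T_1$. Cauchy--Schwarz gives $\int\delta^{-1/2}\sK\le\sqrt{T_1}$. So Lemma \ref{Linf} yields
\begin{equation}\label{Bfin}
\sB_0\le C\eps^{-1/2},\qquad\int_{-2\ell}^t\sB^2\d s\le C\big(T_1+\sqrt{T_1}+\eps\delta\big).
\end{equation}
Choose $T$ and $\ell_0$ small. By \eqref{ode} and the bounds just obtained, all four inequalities in \eqref{H} hold with a strict improvement. The quantities involved are continuous in time. Since $\eps\sB_0\ls\sqrt\eps$, Lemma \ref{Lloc} continues the solution. Hence $\hat f$ exists up to time $T$, with $F\ge0$. On $[0,T]$ the force vanishes, so $F$ solves \eqref{BE}--\eqref{MBC}.

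For $t\ge0$ we have $g=U^E+U^b+\eps\sQ(U^a)+\hat f$. Proposition \ref{PE}, the bound $\|U^b\|\ls\sqrt\delta$, \eqref{L2est} and \eqref{Bfin} give \eqref{T1b}. At $t=0$ we have $\|\hat f(0)\|\ls\sqrt{\delta\ell}$ and $\|U^E(0)-U^{in}\|\ls\ell$. Integrating \eqref{CEb} in time also bounds the wall trace of $U^E(0)-U^{in}$ by $C\ell$. Hence $\|U^b(0)-\I(V^{b,in})(\bar x,x_3/\delta)\|\ls\delta+\ell$. This proves \eqref{T1a}.\qed

\section{Derivation of the Prandtl system}\label{S5}

We prove Theorem \ref{T2}. Write $a^\delta(t,\bar x,z)=a(t,\bar x,\delta z)$, so that $\|a^\delta\|=\delta^{-1/2}\|a\|$. In this section $(\rho,u,\theta)$ and $p$ are the components of $U$, and $t\in[0,T]$. Local spaces include the boundary $z=0$. We pass to subsequences freely; Step 5 shows that the whole sequence converges.

\emph{Step 1: bounds.} By Proposition \ref{PE} and interpolation, $(U^E)^\delta\to\I(u^0,\theta^0)|_{x_3=0}$ locally uniformly. By \eqref{L2est}, the function $(U-U^E)^\delta=(U^b+W)^\delta$ obeys the analytic bound in \eqref{class} for $n\le N$, and its $z$-derivative is bounded in $L^2_tL^2$. We also have $\delta^{-1}\varphi(\delta z)\to z$ and \eqref{Bfin}. So a weak limit $V^P$ of $(\bar u,\theta)^\delta$ satisfies all of \eqref{class}.

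Next, $G^\delta/\eta$ is bounded in $L^2_tL^2_{\bar x,z}L^2(\nu\,\mathrm dv)$, and $G^\delta\to0$ in $L^\infty_tL^2$ by \eqref{Kflat}. Since $\eps|U|\ls\sqrt\eps$, it follows that $g^\delta-U^\delta\to0$ in $L^\infty_tL^2_{loc}$. By \eqref{u3p},
\[
\sup_{x_3}\|p-p^E\|^2_{L^2(\Omega_0)}\ls\sE(\sE+\eps\sqrt\delta)\ls\delta,
\]
so $p^\delta\to0$. The conservation of mass reads
\[
\p_z(u_3^\delta/\delta)=-\l\sqrt\mu,(\p_0+\bar v\cdot\bn)g^\delta\r,\qquad u_3|_{z=0}=0 .
\]
Hence $u_3^\delta/\delta$ is bounded in $L^\infty_tL^2_{loc}$ and converges weakly to $w^P$. In particular $g^\delta\rightharpoonup\I(V^P)$. Finally, $\sE(0)^2\ls\delta\ell$, so $(\bar u,\theta)^\delta(0)$ converges in $L^2_{loc}$ to the initial value in \eqref{Pr}.

\emph{Step 2: the fluxes.} Equation \eqref{geq} is equivalent to
\[
\L(G/\eta)=-\delta\D g+\eps\Gamma(2\sM(U)+G,G/\eta).
\]
After rescaling, the last term tends to zero in $L^2_tL^2_{\bar x,z}L^2(\nu^{-1}\mathrm dv)$, since $\eps\sB\to0$. In the sense of distributions,
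\[
(\delta\D g)^\delta\to v_3\p_z\I(V^P)=\sum_{i\le2}\A_{i3}\p_zu^P_i+\B_3\p_z\theta^P .
\]
Test against $\L^{-1}\A_{i3}$ and $\L^{-1}\B_3$. For $i=1,2$, weakly in $L^2$,
\begin{equation}\label{visc}
\l\A_{i3},G^\delta/\eta\r\rightharpoonup-\kappa_1\p_zu_i^P,\qquad\tfrac25\l\B_3,G^\delta/\eta\r\rightharpoonup-\kappa_2\p_z\theta^P .
\end{equation}
By Lemma \ref{LM},
\begin{equation}\label{conv}
\l\A,\sQ\r=u\otimes u-\tfrac13|u|^2I+O(\eps|U|^3),\qquad\tfrac25\l\B,\sQ\r=u\theta+O(\eps|U|^3).
\end{equation}
In the components $\A_{13},\A_{23},\B_3$ the error is $O(\eps|u_3||U|^2)$.

On the wall, for $\phi\in\{v_1\sqrt\mu,\ v_2\sqrt\mu,\ \frac{|v|^2-5}2\sqrt\mu\}$, condition \eqref{gbc} gives
\begin{equation}\label{wall}
\eta^{-1}\l v_3\phi,g\r=-\frac\alpha\eta\int_{v_3<0}|v_3|\,\phi\,(I-P_\gamma)g\d v .
\end{equation}
By \eqref{sup} and \eqref{Bfin}, the trace of $g-U$ tends to zero in $L^2(|v_3|\d v\d\bar x\d t)$. Also $(I-P_\gamma)U=(\bar u\cdot\bar v+\theta\frac{|v|^2-4}2)\sqrt\mu$ on the wall. With $U$ in place of $g$, the integral in \eqref{wall} therefore equals $u_1/\sqrt{2\pi}$, $u_2/\sqrt{2\pi}$ and $2\theta/\sqrt{2\pi}$, respectively.

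\emph{Step 3: compactness.} The conservation laws give
\begin{gather*}
\p_t\l v\sqrt\mu,g\r+\eps^{-1}\nabla\l\tfrac13|v|^2\sqrt\mu,g\r+\dv\l\A,\sQ+G/\eps\r=0,\\
\p_t\l\tfrac{|v|^2-5}5\sqrt\mu,g\r+\tfrac25\dv\l\B,\sQ+G/\eps\r=0 .
\end{gather*}
Test the second law with a function of $(\bar x,z)$. Test the first with the field $(\p_z\Phi,-\delta\bn\cdot\Phi)$, where $\Phi(\bar x,z)\in\R^2$ vanishes at $z=0$. This field is divergence free and tangent to the wall, so the pressure disappears. All test functions are smooth and compactly supported. If $\fa=\infty$, they also vanish near $z=0$.

By Steps 1 and 2, every flux term, including the wall term, is bounded in $L^2_t$. So the tested moments are equicontinuous in time. They differ by $o(1)$, uniformly in $t$, from the corresponding integrals of $\theta^\delta$ and $\bar u^\delta\cdot\p_z\Phi$.

To reach a general vector test function $\phi$, fix $\beta\in C_c^\infty(1,2)$ with $\int\beta=1$, and put $\beta_L(z)=L^{-1}\beta(z/L)$. Then
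\begin{equation}\label{split}
\phi=\p_z\Phi+\beta_L\int_0^\infty\phi\d z
\end{equation}
for an admissible $\Phi$. The pairing of the last term with $\bar u^\delta-\bar u^0|_{x_3=0}$ is $O(L^{-1/2})+o(1)$, uniformly in $t$. Hence $(\bar u,\theta)^\delta\to V^P$ weakly in $L^2_{loc}$, uniformly in time. The sequence is bounded in $L^2_tH^1_{loc}$. So it converges strongly in $L^2_tL^2_{loc}$, and so do its traces on $z=0$. With Step 1, this gives the convergence asserted in the theorem.

\emph{Step 4: the limit system.} We may now pass to the limit in the tested conservation laws, using \eqref{visc}--\eqref{wall}. The part $|u|^2I$ of \eqref{conv} drops out because the test field is divergence free. The remaining components of $G/\eps=\delta G/\eta$ vanish in the limit. We obtain the weak form of \eqref{Pr}, including the Robin conditions if $\fa<\infty$, except that the momentum equation is tested only with functions $\p_z\Phi$.

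For a general $\phi$, use \eqref{split} and let $L\to\infty$. By \eqref{class}, $V^b\in L^\infty_tL^2$ and $w^P=-z\bn\cdot\bar u^0|_{x_3=0}+O(\sqrt z)$ in $L^2(\Omega_0)$. Therefore, in distributions of $(t,\bar x)$,
\[
\int\beta_L\big\{\p_t\bar u^P+\bn\cdot(\bar u^P\otimes\bar u^P)+\p_z(w^P\bar u^P)-\kappa_1\p_z^2\bar u^P\big\}\d z\to(\p_t\bar u^0+\bar u^0\cdot\bn\bar u^0)|_{x_3=0}.
\]
The right side is $-\bn\pi|_{x_3=0}$, which identifies the pressure. If $\fa=\infty$, then \eqref{slip} and \eqref{L2est} give
\[
\int_0^T\|(\bar u,\theta)|_{z=0}\|^2_{L^2(\Omega_0)}\d t\ls\eps\delta/\alpha\to0 .
\]
This is the Dirichlet condition.

\emph{Step 5: uniqueness.} Let $V'=V_1-V_2$ be the difference of two solutions in the class \eqref{class}. In the energy estimate for $V'$, the transport by $(\bar u_1,w_1)$ drops out and the boundary term has a good sign. Hardy's inequality gives $\|(w_1-w_2)/z\|\le C\|\bn V'\|$. Hence
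\[
\frac{\mathrm d}{\mathrm dt}\|V'\|^2\le C\big(\|\bn V_2\|_{L^\infty}+\|z\p_zV_2\|_{L^\infty}\big)\|V'\|\big(\|V'\|+\|\bn V'\|\big),
\]
and the first bracket belongs to $L^1_t$. By the analytic bound in \eqref{class}, $\|\bn V'\|\le k\|V'\|+Ce^{-k/C}$ for all $k\ge1$. Optimizing in $k$ gives $\|\bn V'\|\le C\|V'\|\log(C/\|V'\|)$. Osgood's lemma yields $V'=0$, and Theorem \ref{T2} is proved.\qed

\end{document}
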